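\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\QT}{\mathrm{QT}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Cstar}{\mathrm{C}^*}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{One and two commutators in pure $\Cstar$-algebras}
\author{Claude}
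\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a pure $\Cstar$-algebra whose 2-quasitraces are traces, every element annihilated by the bounded traces is a sum of two commutators, and two is best possible. If the algebra is also simple and unital, such an element is a single commutator unless it is a nonzero scalar.
\end{abstract}

\maketitle

\section{Introduction}
How many commutators does it take to express a trace zero element of a $\Cstar$-algebra? For matrices the answer is one, by Shoda's theorem. For bounded operators on a separable infinite dimensional Hilbert space it is two, and Brown and Pearcy \cite{BP} determined the operators for which one is enough. Fack \cite{Fack} obtained a finite bound for simple unital AF algebras. Marcoux \cite{Marcoux} and Kaftal, Ng, and Zhang \cite{KNZ} reached the bound two for classes of simple unital $\Cstar$-algebras of real rank zero. Ng and Robert \cite{NR} dispensed with projections, simplicity, and the unit. They showed that seven commutators suffice in any pure $\Cstar$-algebra whose 2-quasitraces are traces, and three in the unital case. Here we find the optimal number for their class, and we determine the single commutators in its simple unital members.

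We write $[x,y]=xy-yx$, and $[A,A]$ for the linear span of these commutators in a $\Cstar$-algebra $A$. Its closure $\overline{[A,A]}$ is the common kernel of the bounded traces on $A$ (\cite{CP}). As in \cite{Winter}, $A$ is called pure if its Cuntz semigroup is almost unperforated and almost divisible. Every $\Cstar$-algebra that absorbs the Jiang-Su algebra $\ZZ$ is pure (\cite{Rordam}).

\begin{theorem}\label{two}
There is a universal constant $C$ with the following property. Let $A$ be a pure $\Cstar$-algebra on which every lower semicontinuous $[0,\infty]$-valued 2-quasitrace is a trace. Then each $h\in\overline{[A,A]}$ can be written as
\[
h=[x_1,y_1]+[x_2,y_2],
\]
where $x_i,y_i\in A$ and $\|x_i\|\cdot\|y_i\|\leq C\|h\|$ for $i=1,2$.
\end{theorem}

The hypotheses are those of \cite[Theorem 1.1]{NR}. The number two cannot be lowered. Indeed, the Cuntz algebra $\OO_2$ satisfies the hypotheses and has no nonzero bounded trace, while its unit is not a commutator by the Wintner-Wielandt theorem. In the simple unital case, scalars turn out to be the only obstruction:

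\begin{theorem}\label{one}
Let $A$ be a unital pure $\Cstar$-algebra whose bounded 2-quasitraces are traces, and let $h\in\overline{[A,A]}$.
\begin{enumerate}[(i)]
\item If $A$ is simple, then $h$ is a commutator if and only if it is not a nonzero multiple of the unit. In particular, if $A$ is simple and has a tracial state, then $\overline{[A,A]}$ is exactly the set of commutators of $A$.
\item If $A$ is $\ZZ$-stable and the image of $h$ in every simple quotient of $A$ is nonscalar, then $h$ is a commutator.
\end{enumerate}
\end{theorem}

The closest earlier result is due to Cui and Ma \cite{CM}. They prove the conclusion of (i) for simple unital $\Cstar$-algebras that are purely infinite, and for those that have real rank zero, a tracial state, strict comparison of projections, and either a unique trace or stable rank one. Their proof depends on decomposing the unit into small projections, and they leave open the cases of $\ZZ$ and of the reduced free group $\Cstar$-algebras. Theorem \ref{one} settles both (Example \ref{examples}). For $\ZZ$, Burgstaller \cite{Bur} has shown that a selfadjoint element of trace zero is a single self-commutator, which gives two commutators for a general element. Approximation by commutators in selfless $\Cstar$-algebras is studied in \cite{Rav}.

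Both of our proofs use the finite bound of Ng and Robert, applied in a small hereditary subalgebra; the value seven plays no special role. For Theorem \ref{two}, the main new step is to place a given element inside a hereditary subalgebra of the form $M_n(B)$, up to an error of small rank. For Theorem \ref{one}, we construct a square zero element $N$ near which every trace zero element is a commutator, and we show that scalar multiples of conjugates of $h$ approach $N$. Perturbing a well chosen commutator is also a step in Tran's work on matrices \cite{Tran}.

The paper is arranged as follows. Section \ref{matrices} contains three lemmas on matrices over a $\Cstar$-algebra. In Section \ref{comparison} we collect what we need about comparison and divisibility, and prove the approximation result just described. Theorem \ref{two} is proven in Section \ref{prooftwo} and Theorem \ref{one} in Section \ref{proofone}. The last section ends with examples and with the cases that remain open.

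\section{Commutators in matrix algebras}\label{matrices}
For a positive element $a$ of a $\Cstar$-algebra $A$ we set $\her(a)=\overline{aAa}$. We begin with a standard form of Cohen factorization.

\begin{lemma}\label{cohen}
Let $z_1,\dots,z_k$ be contractions in a $\Cstar$-algebra $B$, and let $s_0\in B$ be a positive contraction. There exist a positive contraction $c\in B$ and $w_1,\dots,w_k\in B$ such that $s_0\in\her(c)$, $z_i=cw_ic$, and $\|w_i\|\leq 2k+1$ for all $i$.
\end{lemma}
\begin{proof}
Put $s=(2k+1)^{-1}\big(s_0+\sum_i(|z_i|+|z_i^*|)\big)$ and $c=s^{1/4}$. By polar decomposition, $z_i=p_iq_i$ with $p_i,q_i\in B$, $p_ip_i^*=|z_i^*|$, and $q_i^*q_i=|z_i|$. The last two elements are at most $(2k+1)s$. By \cite[Proposition 1.4.5]{Pedersen}, $p_i=cp_i'$ and $q_i=q_i'c$ for some $p_i',q_i'\in B$ of norm at most $(2k+1)^{1/2}$. Take $w_i=p_i'q_i'$.
\end{proof}

The next lemma is related to \cite[Lemma 2.2]{Marcoux} and \cite[Lemma 2.6]{NR}. The constructions there add scalars to the diagonal of one factor. We need both factors to lie in $M_n(B)$ even when $B$ has no unit.

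\begin{lemma}\label{zerodiagonal}
For each $n\geq 2$ there is a constant $C_n$ such that, for any $\Cstar$-algebra $B$, every $z\in M_n(B)$ with zero diagonal equals $[x,y]$ for some $x,y\in M_n(B)$ with $\|x\|\cdot\|y\|\leq C_n\|z\|$.
\end{lemma}
\begin{proof}
Assume that $\|z\|\leq 1$. By Lemma \ref{cohen}, $z_{jk}=cw_{jk}c$, where $c$ is a positive contraction and $\|w_{jk}\|\leq 2n^2+1$. Let $\zeta=e^{2\pi i/n}$ and $x=\diag(\zeta c,\zeta^2c,\dots,\zeta^nc)$.

Fix $j\neq k$. There is a unimodular $\theta$ such that $\alpha=\theta\zeta^j$ and $\beta=-\theta\zeta^k$ both have real part at least $\kappa=\sin(\pi/n)$. For $t>0$, the elements $ce^{-t\alpha c}$ and $ce^{-t\beta c}$ have norm at most $\min(1,(\kappa t)^{-1})$. So the integral
\[
y_{jk}=\theta\int_0^\infty e^{-t\alpha c}z_{jk}e^{-t\beta c}\,dt
\]
converges in $B$, and $\|y_{jk}\|\leq 2\kappa^{-1}\|w_{jk}\|$. Moreover,
\[
\zeta^jc\,y_{jk}-y_{jk}\,\zeta^kc=-\int_0^\infty\frac{d}{dt}\big(e^{-t\alpha c}z_{jk}e^{-t\beta c}\big)\,dt=z_{jk}.
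\]
With $y_{jj}=0$ for all $j$, we get $[x,y]=z$.
\end{proof}

Let $J\in M_7(\C)$ be the matrix with $1$ in the positions $(2,1),\dots,(7,1)$ and $0$ elsewhere. The similarities in the following proof are those of Cui and Ma \cite[Section 2]{CM}. We adapt them to an algebra that has only a local unit.

\begin{lemma}\label{column}
Let $B$ be a $\Cstar$-subalgebra of a $\Cstar$-algebra $D$, and let $e\in D_+$ satisfy $eb=b$ for all $b\in B$. Suppose that every element of $\overline{[B,B]}$ is a sum of seven commutators in $B$. Let $t\in M_7(B)$ be such that $\|t\|<1$ and $\sum_j t_{jj}\in\overline{[B,B]}$. Then $eJ+t$ is a commutator in $M_7(D)$.
\end{lemma}
\begin{proof}
Let $B^+=B\oplus\C$ be the algebra obtained by adjoining a new unit. We first show that $J+t$ is a commutator in $M_7(B^+)$. The elements $u_j=1+t_{j1}$, for $j\geq2$, are invertible. Conjugating by $\diag(1,u_2,\dots,u_7)$, we see that $J+t$ is similar to a matrix $T$ with $T_{j1}=1$ for $j\geq 2$ and with diagonal entries $d_1=t_{11}$ and $d_j=u_j^{-1}t_{jj}u_j$. Bounded traces on $B$ extend to $B^+$, so $\sum_jd_j\in\overline{[B,B]}$. Write $\sum_jd_j=\sum_{j=1}^7[x_j,y_j]$.

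Put $s_j=d_j-[x_j,y_j]$. Let $S$ be the matrix whose first row is $(0,s_2,\dots,s_7)$ and whose other rows vanish. Then $S^2=0$, and the diagonal of $T'=(1+S)T(1-S)$ is
\[
\Big(d_1+\sum_{j\geq 2}s_j,\ d_2-s_2,\dots,d_7-s_7\Big)=([x_1,y_1],\dots,[x_7,y_7]).
\]
Choose scalars $\mu_j$ so that the elements $x_j+\mu_j$ have pairwise disjoint spectra. By Rosenblum's theorem \cite{Rosenblum}, for $j\neq k$ there is $Y_{jk}\in B^+$ with $(x_j+\mu_j)Y_{jk}-Y_{jk}(x_k+\mu_k)=T'_{jk}$. Setting $Y_{jj}=y_j$ gives $T'=[\diag(x_j+\mu_j),Y]$.

Thus $J+t=[X_0+X_1,Y_0+Y_1]$, with $X_0,Y_0\in M_7(\C)$ and $X_1,Y_1\in M_7(B)$. Comparing scalar parts, $[X_0,Y_0]=J$. Since $e^{1/2}$ acts as a unit on $B$, it follows that
\[
[e^{1/2}X_0+X_1,\ e^{1/2}Y_0+Y_1]=eJ+t.\qedhere
\]
\end{proof}

\section{Comparison and divisibility}\label{comparison}
Let $A$ be a $\Cstar$-algebra, $\Cu(A)$ its Cuntz semigroup, and $\QT(A)$ its cone of lower semicontinuous 2-quasitraces. We refer to \cite{APT,ERS} for background. The algebra $A$ is pure if the following two conditions hold in $\Cu(A)$:
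\begin{itemize}
\item $(k+1)x\leq ky$ implies $x\leq y$, for all $k\in\N$;
\item whenever $x'\ll x$ and $k\in \N$, there is $y$ with $ky\leq x$ and $x'\leq(k+1)y$.
\end{itemize}
Hereditary subalgebras of pure $\Cstar$-algebras are pure, and the property that all lower semicontinuous 2-quasitraces are traces also passes to hereditary subalgebras.

For an arbitrary $x\in A\otimes\KK$ we write $[x]$ for the class $[x^*x]=[xx^*]$, and $d_\tau(x)=\lim_k\tau(|x|^{1/k})$ for $\tau\in\QT(A)$. Then $[xy]\leq[x]$, $[xy]\leq[y]$, and $d_\tau(\sum_kx_k)\leq\sum_kd_\tau(x_k)$ for norm convergent series. Equality holds in the last estimate when the terms are positive and pairwise orthogonal. If $x^*x\leq y^*y$, then $[(|x|-\epsilon)_+]\leq[(|y|-\epsilon)_+]$ for all $\epsilon>0$.

By a \emph{copy} of $b\in(A\otimes\KK)_+$ we mean an element $zz^*$ such that $z^*z=b$. If $z=w|z|$ is the polar decomposition in the bidual, then $w\,\overline{b(A\otimes\KK)}\subseteq A\otimes\KK$, and conjugation by $w$ is an isomorphism $\her(b)\to\her(zz^*)$ that preserves Cuntz classes. The hereditary subalgebra generated by $m$ pairwise orthogonal copies of $b$ can be identified with $M_m(\her(b))$. If $m[b]\leq[a]$ and $\epsilon>0$, then $\her(a)$ contains $m$ pairwise orthogonal copies of $(b-\epsilon)_+$.

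We use the following known results.

\begin{theorem}\label{known}
Let $A$ be a pure $\Cstar$-algebra and $a,b\in(A\otimes\KK)_+$.
\begin{enumerate}[(i)]
\item \cite[Proposition 6.2]{ERS} If $d_\tau(b)\leq\gamma d_\tau(a)$ for some $\gamma<1$ and all $\tau\in\QT(A)$, then $[b]\leq[a]$.
\item \cite[Lemma 4.5]{NR} If the same holds with $\gamma<1/2$, then $\her(a)$ contains a copy of $b$.
\item \cite[Theorems 1.1 and 4.10, Remark 3.7]{NR} Suppose that every $\tau\in\QT(A)$ is a trace, or else that $\mathrm{Prim}(A)$ is compact and every densely finite $\tau\in\QT(A)$ is a trace. Then each $h\in\overline{[A,A]}$ is a sum of seven commutators $[x_i,y_i]$ with $\|x_i\|\cdot\|y_i\|\leq C_0\|h\|$, where $C_0$ is universal.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{traces}
Let $c$ be a strictly positive element of $A$, let $b\in A_+$, and let $B=\her(b)$. Suppose that there is a constant $K$ such that $d_\tau(c)\leq Kd_\tau(b)$ for all $\tau\in\QT(A)$. Then $\overline{[A,A]}\cap B=\overline{[B,B]}$.
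\end{lemma}
\begin{proof}
A bounded trace on $B$ extends to a lower semicontinuous trace $\tau$ on $A$ (\cite[Proposition 5.2.7]{Pedersen}). The extension is bounded, because $\|\tau\|=d_\tau(c)\leq Kd_\tau(b)<\infty$. Hence every bounded trace on $B$ vanishes on $\overline{[A,A]}\cap B$.
\end{proof}

Our next aim is to exhaust the range of an element by pairwise orthogonal matrix algebras. Each is removed by means of a positive contraction $p$ that acts on it as a unit. The point of the following lemma is that the part of $p$ lying outside the matrix algebra can be given small rank.

\begin{lemma}\label{step}
Let $A$ be pure, $x\in A$, $n,L\in\N$, and $\delta>0$. There exist positive contractions $u,p\in\her(xx^*)$ such that
\begin{enumerate}[(i)]
\item $pu=u$, and $u$ is a sum of $n$ pairwise orthogonal copies of one positive element,
\item $[(|x|-\delta)_+]\leq3[u]$,
\item $L[p-u]\ll[(1-p)x]$.
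\end{enumerate}
\end{lemma}
\begin{proof}
Let $m=2nL$. By almost divisibility there is $b_0\in(A\otimes\KK)_+$ with $m[b_0]\leq[x]$ and $[(|x|-\delta/2)_+]\leq(m+1)[b_0]$. Choose $\epsilon>0$ such that
\[
[(|x|-\delta)_+]\leq(m+1)[(b_0-2\epsilon)_+],
\]
and put $b=(b_0-\epsilon)_+$. We regard $M_m(\her(b))$ as a hereditary subalgebra of $\her(xx^*)$.

Choose $0<t_0<t_1<\dots<t_{2L}=\epsilon$. Let $\phi_i$ be the continuous function that is $0$ on $[0,t_{i-1}]$, is $1$ on $[t_i,\infty)$, and is linear in between. Define
\[
p=\Big(\bigoplus_{l=1}^L\phi_{2l-1}(b)\otimes1_n\Big)\oplus0_{nL},\qquad
u=\Big(\bigoplus_{l=1}^L\phi_{2l}(b)\otimes1_n\Big)\oplus0_{nL}.
\]
Then (i) holds. We have $[u]\geq nL[(b-\epsilon)_+]$ and $3nL\geq m+1$, which gives (ii).

The function $\phi_{2l-1}-\phi_{2l}$ vanishes outside $(t_{2l-2},t_{2l})$, and these intervals are disjoint. Hence $[p-u]\leq n[(b-t_0)_+]$. The element $0_{nL}\oplus(b\otimes1_{nL})$ lies in $\overline{xA}$ and is fixed by $1-p$, so it lies in $\overline{(1-p)xA}$. Therefore
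\[
L[p-u]\leq nL[(b-t_0)_+]\ll nL[b]\leq[(1-p)x].\qedhere
\]
\end{proof}

\begin{proposition}\label{cover}
Let $A$ be pure, $c\in A$ a contraction, and $n,L\in\N$. There exist pairwise orthogonal copies $f_1,\dots,f_n\in A_+$ of one positive element and, with $f=\sum_if_i$, an element $c'\in\overline{fA}$ such that $\|c'\|\leq2L$ and
\[
d_\tau(c-c')\leq\frac6L\,d_\tau(f)\qquad\text{for all }\tau\in\QT(A).
\]
\end{proposition}
\begin{proof}
For $j\geq 1$, let $I_j$ be the set of integers $k$ with $(j-1)L\leq k<jL$. Starting from $x_0=c$, we construct elements $x_k,u_k,p_k$ such that $\|x_k\|\leq2^{1-j}$ for $k\in I_j$, and $[x_{k+1}]=[(1-p_k)x_k]$.

Suppose that $x_k$ has been defined, with $k\in I_j$. Choose $0<\delta_k\leq2^{-j}$. If $k\geq1$, take $\delta_k$ so small that
\begin{equation}\label{transition}
L[p_{k-1}-u_{k-1}]\leq[(|x_k|-\delta_k)_+].
\end{equation}
This is possible by Lemma \ref{step} (iii) at the previous step. Apply Lemma \ref{step} to $x_k$ and $\delta_k$ to get $u_k$ and $p_k$, and put $y_k=(1-p_k)x_k$. If $k$ is not the last element of $I_j$, let $x_{k+1}=y_k$. If it is, let
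\[
x_{k+1}=y_kg_j(|y_k|),\qquad r_j=y_k-x_{k+1},
\]
where $g_j(t)=\min(1,2^{-j}/t)$ and $g_j(0)=1$. Then $\|x_{k+1}\|\leq2^{-j}$ and $|r_j|=(|y_k|-2^{-j})_+$. Since $g_j(|y_k|)$ is an invertible contraction in the unitization, in both cases we have
\[
\overline{x_{k+1}A}=\overline{y_kA}\subseteq\overline{x_kA},\qquad
x_{k+1}^*x_{k+1}\leq y_k^*y_k\leq x_k^*x_k.
\]
This completes the construction.

We have $u_ky_k=0$ and $u_l\in\overline{y_kA}$ for $l>k$. So the $u_k$ are pairwise orthogonal. Hence $f=\sum_k2^{-k}u_k$ is a sum of $n$ pairwise orthogonal copies of one positive element, and $d_\tau(f)=\sum_kd_\tau(u_k)$. Let $c'=\sum_ku_kx_k\in\overline{fA}$. Then $\|c'\|\leq\sum_k\|x_k\|\leq2L$. Summing the differences $x_k-x_{k+1}$, we get
\[
c-c'=\sum_{k\geq0}(p_k-u_k)x_k+\sum_{j\geq1}r_j,
\]
and both series converge absolutely.

By \eqref{transition} and Lemma \ref{step} (ii), $Ld_\tau(p_k-u_k)\leq3d_\tau(u_{k+1})$. For every $k\in I_j$ we also have $[r_j]\leq[(|x_k|-\delta_k)_+]\leq3[u_k]$, whence $Ld_\tau(r_j)\leq3\sum_{k\in I_j}d_\tau(u_k)$. So each of the two series contributes at most $\frac3Ld_\tau(f)$ to $d_\tau(c-c')$.
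\end{proof}

\section{Proof of Theorem \ref{two}}\label{prooftwo}
One commutator will move $h$ into a matrix algebra and clear its diagonal at the same time. Lemma \ref{zerodiagonal} will supply the other.

\begin{proof}[Proof of Theorem \ref{two}]
Let $h\in\overline{[A,A]}$ with $\|h\|\leq1$. Only countably many elements are needed to approximate $h$ by sums of commutators. Passing to the hereditary subalgebra that they generate, we may assume that $A$ is $\sigma$-unital. By Lemma \ref{cohen}, $h=cwc$, where $c$ is a strictly positive contraction and $\|w\|\leq3$.

Apply Proposition \ref{cover} to $c$, with $n=16$ and $L=36n$. Put $r=c-c'$ and $B=\her(f_1)$, and identify $\her(f)$ with $M_n(B)$, so that $B$ is the top left corner. Since
\[
d_\tau(c)\leq d_\tau(c')+d_\tau(r)\leq2n\,d_\tau(f_1)\qquad(\tau\in\QT(A)),
\]
Lemma \ref{traces} gives $\overline{[A,A]}\cap B=\overline{[B,B]}$.

We have $h=h'+h''$, where
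\[
h'=c'w(c')^*\in M_n(B),\qquad h''=rwc+c'wr^*.
\]
Moreover $d_\tau(h'')\leq2d_\tau(r)\leq\frac13d_\tau(f_1)$ for all $\tau\in\QT(A)$. By Theorem \ref{known} (ii), there is $\beta\in A$ with $\beta^*\beta=|h''|$ and $\beta\beta^*\in B$. Let $h''=v|h''|$ be the polar decomposition, and let $\alpha=v\beta^*\in A$. Then
\[
h''=\alpha\beta,\qquad\alpha\in\overline{Af_1},\qquad\beta\in\overline{f_1A}.
\]
In particular, the element $g=h-[\alpha,\beta]=h'+\beta\alpha$ lies in $M_n(B)\cap\overline{[A,A]}$.

Suppose that $P,Q\in M_n(B)$, that the first column of $P$ is zero, and that the first row of $Q$ is zero. Then $\alpha Q=0$ and $P\beta=0$, so
\begin{equation}\label{remainder}
h-[\alpha+P,\beta+Q]=g-[P,Q]+\beta P+Q\alpha.
\end{equation}
The right side lies in $M_n(B)$. The matrix $\beta P$ is supported in the first row and has zero first column, so its diagonal vanishes. Likewise the diagonal of $Q\alpha$ vanishes. We now choose $P$ and $Q$ so that $[P,Q]$ has the same diagonal as $g$.

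By \emph{placing $(p,q)$ at $(i,j)$} we mean setting $P_{ij}=p$ and $Q_{ji}=q$. This contributes $pq$ to the $i$-th diagonal entry of $[P,Q]$ and $-qp$ to the $j$-th, and the contributions of distinct positions add up. We may use any position with $j\neq1$.

For $i\neq2$, factor $g_{ii}=p_iq_i$ in $B$, with $\|p_i\|=\|q_i\|=\|g_{ii}\|^{1/2}$, and place $(p_i,q_i)$ at $(i,2)$. All diagonal entries are now correct except the second, which still lacks
\[
t=g_{22}+\sum_{i\neq2}q_ip_i.
\]
The element $t$ differs from $g$ by a sum of commutators, so $t\in\overline{[A,A]}\cap B=\overline{[B,B]}$. By Theorem \ref{known} (iii), $t=\sum_{\nu=1}^7[a_\nu,b_\nu]$, where $a_\nu,b_\nu\in B$ have norm at most $(C_0\|t\|)^{1/2}$. For each $\nu$, let $j=2\nu+1$ and place
\[
(a_\nu,b_\nu)\text{ at }(2,j),\qquad(-b_\nu,a_\nu)\text{ at }(2,j+1),\qquad(b_\nu,a_\nu)\text{ at }(j,j+1).
\]
These three contribute $[a_\nu,b_\nu]$ to the second diagonal entry, and their contributions to the entries $j$ and $j+1$ cancel. No position has been used twice. Let all remaining entries of $P$ and $Q$ be zero.

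The right side of \eqref{remainder} now has zero diagonal, so it is a commutator by Lemma \ref{zerodiagonal}. Finally, $n$ and $L$ are fixed numbers. Hence the norms of $c'$, $h'$, $h''$, $\alpha$, $\beta$, $g$, $t$, $P$, and $Q$ are bounded by universal constants, and so are the factors given by Lemma \ref{zerodiagonal}.
\end{proof}

\section{Proof of Theorem \ref{one}}\label{proofone}
An element of $A$ is \emph{full} if it generates $A$ as a closed two-sided ideal. Both parts of Theorem \ref{one} will follow from the next result.

\begin{theorem}\label{general}
Let $A$ be a unital pure $\Cstar$-algebra whose bounded 2-quasitraces are traces, and let $h\in\overline{[A,A]}$. Suppose that $x_0hx_0$ is full for some $x_0\in A$ with $x_0^2=0$. Then $h$ is a commutator.
\end{theorem}

We fix $A$, $h$, and $x_0$ as in this statement until the end of its proof. For $g\in A$, let
\[
\CC(g)=\overline{\{\lambda sgs^{-1}\mid\lambda\in\C\setminus\{0\},\ s\in A\text{ invertible}\}}.
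\]
Note that $g'\in\CC(g)$ implies $\CC(g')\subseteq\CC(g)$. If $y^2=0$, then
\[
(1+ty)g(1-ty)=g+t[y,g]-t^2ygy.
\]
Rescaling and letting $t\to\infty$, we obtain
\begin{equation}\label{sandwich}
ygy\in\CC(g),\qquad\text{and}\qquad yg\in\CC(g)\ \text{ if }gy=0.
\end{equation}

\begin{lemma}\label{piece}
There exist a full element $k\in A_+$ and a partial isometry $v\in A^{**}$ such that $v^2=0$, $v^*vk=k$, $v\,\overline{kA}\subseteq A$, and $vz\in\CC(h)$ for every positive $z\in\her(k)$.
\end{lemma}
\begin{proof}
The element $x=x_0hx_0$ is full, has square zero, and belongs to $\CC(h)$. Let $x=v|x|$ be its polar decomposition; then $v^2=0$ and $|x|v=0$. Since $A$ is unital, $k=(|x|-\epsilon)_+$ is full for some $\epsilon>0$.

Let $\phi\geq0$ be continuous, with $\phi(0)=0$ and $t\phi(t)^2=1$ for $t\geq\epsilon$. The element $y_1=\phi(|x|)v^*$ of $A$ has square zero, so $x_1=y_1xy_1=|x|\phi(|x|)^2v^*$ is in $\CC(h)$. For a positive $z\in\her(k)$, the element $y_2=vz^{1/2}$ also has square zero, and $y_2x_1y_2=vz$.
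\end{proof}

Next we fill most of $A$ with copies of one small element, some of which are matched by $v$. The dimension count is similar to the one in \cite[Proposition 4.9]{NR}.

\begin{lemma}\label{rays}
There exist $n\geq20$, $b\in A_+$, and partial isometries $\iota_j^\pm\in A^{**}$, for $1\leq j\leq n$, with the following properties:
\begin{enumerate}[(i)]
\item $\her(b)=M_7(\her(b_0))$ and $b=b_0\otimes1_7$, for some $b_0\in A_+$.
\item The $2n$ partial isometries have pairwise orthogonal ranges and map $\overline{bA}$ into $A$. Their common initial projection is the support projection of $b$, which also equals $\iota_1^+$.
\item $[1]\leq(2n+2)[(b-8)_+]$.
\item $\iota_l^\pm b(\iota_l^\pm)^*\in\her(k)$ and $\iota_{10+l}^\pm=v\iota_l^\pm$, for $1\leq l\leq10$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $K\in\N$ with $[1]\leq K[k]$, and an odd integer $R=2n+1\geq21(K+1)$. Apply almost divisibility to $[1]\ll[1]$, with the integer $7R$. Taking the direct sum of seven copies of the resulting element, we get $b_1\in(A\otimes\KK)_+$ and $\delta>0$ such that
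\[
R[b_1]\leq[1]\leq(R+1)[(b_1-3\delta)_+].
\]
Put $b_2=(b_1-\delta)_+$ and $b_3=(b_1-2\delta)_+$.

Since $21(K+1)[b_1]\leq K[k]$, almost unperforation gives $21[b_1]\leq[k]$. So $\her(k)$ contains $21$ pairwise orthogonal copies of $b_2$. Twenty of them, together with their conjugates by $v$, form $40$ pairwise orthogonal copies of $b_2$, all orthogonal to the twenty-first. Let $p$ be the sum of the corresponding $40$ copies of $\min(1,b_2/\delta)$. For $\tau\in\QT(A)$,
\[
Rd_\tau(b_2)\leq d_\tau(1)\leq40d_\tau(b_2)+d_\tau(1-p).
\]
Also $d_\tau(b_2)\leq d_\tau(1-p)$, because of the twenty-first copy. Therefore $(R-40)d_\tau(b_2)\leq d_\tau(1-p)$, whether $d_\tau(b_2)$ is finite or not. By Theorem \ref{known} (i), $(R-41)[b_2]\leq[1-p]$.

Thus $\her(1-p)$ contains $R-41$ pairwise orthogonal copies of $b_3$. They are orthogonal to the $40$ copies of $b_3$ obtained by cutting down the copies of $b_2$ above, since $p$ acts as a unit on the latter. This gives $R-1=2n$ copies in all. Let $b$ be $8/\delta$ times one of the twenty lying in $\her(k)$. Let the $\iota_j^\pm$ be the partial isometries carrying this copy onto the $2n$ copies, labelled so that (iv) holds.
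\end{proof}

We let $\rho$ range over the $2n$ labels $(j,\pm)$, and write $\iota_\rho$ for $\iota_j^\pm$. For $1\leq i\leq9$, define
\[
e_i=\min\big(1,(b-i+1)_+\big),\qquad G_i=\sum_\rho\iota_\rho e_i\iota_\rho^*,\qquad H_i=1-G_i.
\]
For $i<j$ we have $e_ie_j=e_j$, $H_iG_j=0$, and $H_jH_i=H_i$. Put
\[
E=\her(e_8),\qquad F=\her(e_9),\qquad g_\rho=\iota_\rho e_2\iota_\rho^*.
\]
By Lemma \ref{rays} (i), $E$ and $F$ are algebras of $7\times7$ matrices. The scalar matrix $J$ of Section \ref{matrices} acts on them as a multiplier and commutes with $b$.

Choose distinct unimodular numbers $\lambda_\rho$ and form the normal element
\[
a=\sum_\rho\lambda_\rho\,\iota_\rho\min(b,6)\,\iota_\rho^*.
\]
Its spectrum lies on $2n$ segments issuing from $0$. On $\iota_\rho E\iota_\rho^*$ it acts, from either side, as the scalar $6\lambda_\rho$. Let $\mathcal P$ be the finite set consisting of the pairs
\[
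(g_\rho,g_{\rho'})\ \text{ for }\rho\neq\rho',\qquad(G_4,H_2),\qquad(H_5,G_7),
\]
and let $\OO$ be the algebraic sum of the spaces $\overline{pAq}$, for $(p,q)\in\mathcal P$. This space takes the place of the matrices with zero diagonal. We will often use that $\iota_\rho\her(e_2)\iota_{\rho'}^*\subseteq\OO$ for $\rho\neq\rho'$.

\begin{lemma}\label{offdiagonal}
If $\xi\in\sum_\rho\iota_\rho E\iota_\rho^*$ has sufficiently small norm, then every element of $\OO$ has the form $[a+\xi,y]$ with $y\in A$.
\end{lemma}
\begin{proof}
The elements $a$, $g_\rho$, $G_i$, $H_i$ lie in one commutative $\Cstar$-subalgebra. View them as functions on its spectrum, and let $S_p$ be the compact set of values taken by $a$ on the support of $p$. Then
\[
S_{g_\rho}\subseteq\lambda_\rho[1,6],\qquad S_{H_i}\subseteq\{|z|\leq i\},\qquad S_{G_i}\subseteq\{|z|\geq i-1\}\qquad(i\leq 7).
\]
So $S_p\cap S_q=\varnothing$ for $(p,q)\in\mathcal P$.

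On the Banach space $\overline{pAq}$, left and right multiplication by $a$ are commuting operators. By functional calculus, their spectra lie in $S_p$ and $S_q$ respectively. Hence $y\mapsto[a,y]$ is invertible on $\overline{pAq}$. The element $\xi$ commutes with $p$ and $q$, so $y\mapsto[a+\xi,y]$ also preserves $\overline{pAq}$, and it is invertible there when $\|\xi\|$ is small. As $\mathcal P$ is finite, the lemma follows.
\end{proof}

We now construct the element $N$. By Lemma \ref{rays} and the relation $H_6G_9=0$, both $2n\,d_\tau(e_1)$ and $d_\tau(H_6)+2n\,d_\tau(e_9)$ are at most $d_\tau(1)$, and $d_\tau(1)\leq(2n+2)d_\tau(e_9)$. So $d_\tau(e_1)$ and $d_\tau(H_6)$ are at most $2d_\tau(e_9)$; this is trivially true when $d_\tau(e_9)=\infty$. By Theorem \ref{known} (i), $[e_1]\leq3[e_9]$ and $[H_6]\leq3[e_9]$.

It follows that each of $(e_1-\frac12)_+$ and $(H_6-\frac12)_+$ is a sum of three terms $zz^*$ with $z\in\overline{Ae_9}$. Multiplying these $z$ on the left by $(2e_2)^{1/2}$ and $(2H_5)^{1/2}$ respectively, we find $s_2,s_3,s_4\in\overline{e_2Ae_9}$ and $w_8,w_9,w_{10}\in\overline{H_5Ae_9}$ such that
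\begin{equation}\label{frames}
\sum_{l=2}^4s_ls_l^*=e_2,\qquad\sum_{l=8}^{10}w_lw_l^*=H_5.
\end{equation}
Set $(s_5,s_6,s_7)=(s_2,s_3,s_4)$. Write $\sigma_j=\iota_j^++\iota_j^-$ and $\alpha_j=\iota_j^+-\iota_j^-$, and define
\begin{align*}
U_1&=\sigma_1e_8J+\sum_{j\neq1}\sigma_je_8,\\
U_l&=\sum_{j\neq l}\sigma_js_l&&(2\leq l\leq7),\\
U_l&=w_l&&(8\leq l\leq10),
\end{align*}
where $j$ runs from $1$ to $n$. Finally, let
\[
N=\sum_{l=1}^{10}U_l\alpha_l^*\in A.
\]
All the $U_l$ lie in $\overline{Ae_8}$, and $U_l\in\overline{Ae_9}$ for $l\geq2$. We have $s_l\in\her(e_2)$ and $w_l\alpha_l^*\in\overline{H_5AG_7}$. Expanding $N$ term by term therefore gives
\begin{equation}\label{Ndiagonal}
N\in e_8J-\iota_1^-e_8J(\iota_1^-)^*+\OO.
\end{equation}

\begin{lemma}\label{incone}
$N\in\CC(h)$.
\end{lemma}
\begin{proof}
We have $\alpha_j^*\sigma_{j'}=0$ and $e_7\alpha_j^*H_5=0$. Hence, for all $j$ and $l$,
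\begin{equation}\label{orth}
e_7\alpha_j^*U_l=0,\qquad U_le_7=U_l.
\end{equation}
The positive element $z=\sum_{l=1}^{10}\alpha_le_7\alpha_l^*$ lies in $\her(k)$. By Lemmas \ref{piece} and \ref{rays} (iv),
\[
M=vz=\sum_{l=1}^{10}\alpha_{10+l}e_7\alpha_l^*\in\CC(h).
\]
Let $y=\sum_{l=1}^{10}U_l\alpha_{10+l}^*$. By \eqref{orth}, $y^2=0$, $My=0$, and $yM=2N$. Now apply \eqref{sandwich}.
\end{proof}

\begin{lemma}\label{onto}
$A=[N,A]+\OO+F$, where $[N,A]=\{[N,z]\mid z\in A\}$.
\end{lemma}
\begin{proof}
Let $W=[N,A]+\OO$, and write $\equiv$ for congruence modulo $W$. Let $1\leq l\leq10$ and $y\in\overline{e_9A}$. For $z=\iota_l^+y$ we have
\[
Nz=U_ly,\qquad zN=\sum_{l'=1}^{10}\iota_l^+(yU_{l'})\alpha_{l'}^*.
\]
Since $yU_{l'}\in\her(e_2)$ for all $l'$, this shows that
\begin{equation}\label{move}
U_ly\equiv\iota_l^+(yU_l)(\iota_l^+)^*.
\end{equation}

First take $l=1$ and $y=t(\iota_j^+)^*$, where $t\in F$ and $j\neq1$. Then $U_1y\in\iota_j^+t(\iota_j^+)^*+\OO$ and $yU_1=t$. So $\iota_j^+t(\iota_j^+)^*\equiv t$. For $l\geq2$ we have $yU_l\in F$, and \eqref{move} now yields
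\begin{equation}\label{range}
U_ly\in W+F\qquad(2\leq l\leq10,\ y\in\overline{e_9A}).
\end{equation}

Let $z\in A$ be arbitrary. Then $z=H_4z+G_4zH_2+G_4zG_2$. The middle term is in $\OO$. By \eqref{frames} and \eqref{range},
\[
H_4z=H_5H_4z=\sum_{l=8}^{10}U_l(w_l^*H_4z)\in W+F.
\]
Modulo $\OO$, the term $G_4zG_2$ is the sum of the elements $z_\rho=\iota_\rho e_4\iota_\rho^*zg_\rho$.

Fix $\rho=(j,\pm)$. Let $\Lambda$ be one of the sets $\{2,3,4\}$ and $\{5,6,7\}$ that does not contain $j$. For $l\in\Lambda$ put $y_l=s_l^*\iota_\rho^*z_\rho\in\overline{e_9Ag_\rho}$. By \eqref{frames}, $z_\rho=\sum_{l\in\Lambda}\iota_\rho s_ly_l$. Since $l\neq j$, the element $\iota_\rho s_ly_l$ is one of the terms of $U_ly_l$. The other terms have the form $\iota_{\rho'}s_ly_l$ with $\rho'\neq\rho$, and these lie in $\overline{g_{\rho'}Ag_\rho}\subseteq\OO$. Thus $z_\rho\equiv\sum_{l\in\Lambda}U_ly_l\in W+F$.
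\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Consider the smooth map of Banach spaces
\begin{gather*}
\Phi\colon A\oplus\Big(\bigoplus_{(p,q)\in\mathcal P}\overline{pAq}\Big)\oplus F\to A,\\
\Phi(z,(o_{p,q}),t)=\exp(z)\Big(N+\sum o_{p,q}+t\Big)\exp(-z).
\end{gather*}
Its derivative at $0$ sends $(z,(o_{p,q}),t)$ to $[z,N]+\sum o_{p,q}+t$. This is surjective by Lemma \ref{onto}. By Graves's theorem \cite{Graves}, a continuously differentiable map of Banach spaces with surjective derivative at a point sends neighborhoods of that point onto neighborhoods of its image. So every element close enough to $N$ is similar to an element of $N+\OO+t$, for some $t\in F$ with $\|t\|<1$.

By Lemma \ref{incone} and \eqref{Ndiagonal}, some nonzero scalar multiple of $h$ is therefore similar to
\[
g=(e_8J+t)-\iota_1^-e_8J(\iota_1^-)^*+o,\qquad o\in\OO,\quad t\in F,\quad\|t\|<1.
\]
It suffices to show that $g$ is a commutator.

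Every bounded trace vanishes on $g$ and on $e_8J-\iota_1^-e_8J(\iota_1^-)^*$. It also vanishes on $o$, by Lemma \ref{offdiagonal}. Hence $t\in\overline{[A,A]}$. Write $F=M_7(F_0)$, where $F_0=\her((b_0-8)_+)$. By Lemmas \ref{rays} (iii) and \ref{traces}, the sum of the diagonal entries of $t$ lies in $\overline{[F_0,F_0]}$.

The algebra $F_0$ is a full $\sigma$-unital hereditary subalgebra of $A$. So it is pure, its primitive spectrum is compact, and its densely finite lower semicontinuous 2-quasitraces are the restrictions of the bounded 2-quasitraces of $A$. Thus Theorem \ref{known} (iii) applies to $F_0$. By Lemma \ref{column}, used once with $t$ and once with $0$, there are $x,y,x',y'\in E$ such that
\[
[x,y]=e_8J+t,\qquad[x',y']=-e_8J.
\]

Let $\xi=x+\iota_1^-x'(\iota_1^-)^*$ and $\eta=y+\iota_1^-y'(\iota_1^-)^*$. Then $g=[\xi,\eta]+o$ and $[a,\eta]=0$. For small $\epsilon>0$, Lemma \ref{offdiagonal} gives $y''\in A$ with $o=[a+\epsilon\xi,y'']$. Hence
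\[
g=[a+\epsilon\xi,\ \epsilon^{-1}\eta+y''].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
Let $\pi$ be an irreducible representation of $A$ such that $\pi(h)$ is not a scalar. We claim that $\pi(xhx)\neq0$ for some $x\in A$ with $x^2=0$. Choose orthonormal vectors $\xi,\eta$ with $\langle\pi(h)\xi,\eta\rangle\neq0$. By Kadison's transitivity theorem, there are $s=s^*$ and $z$ in $A$ such that
\[
\pi(s)\xi=\xi,\qquad\pi(s)\eta=-\eta,\qquad\pi(z)\eta=\xi,\qquad\pi(z)^*\xi=\eta.
\]
Then $x=s_+zs_-$ has square zero, and $\langle\pi(xhx)\eta,\xi\rangle=\langle\pi(h)\xi,\eta\rangle\neq0$. This proves the claim.

(i) If $h$ is not a scalar, the claim provides a square zero $x$ such that $xhx$ is nonzero, and hence full. So $h$ is a commutator by Theorem \ref{general}. The only scalar commutator is $0$, by the Wintner-Wielandt theorem. If $A$ has a tracial state, then $0$ is also the only scalar in $\overline{[A,A]}$.

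(ii) By the claim, no maximal ideal contains all the elements $xhx$ with $x^2=0$. Since $A$ is unital, finitely many of them, say $x_1hx_1,\dots,x_mhx_m$, generate $A$ as an ideal. Choose nonzero pairwise orthogonal $c_1,\dots,c_m\in\ZZ_+$, and let $x=\sum_ix_i\otimes c_i\in A\otimes\ZZ$. Then $x^2=0$. Since $\ZZ$ is simple, the element
\[
x(h\otimes1)x=\sum_ix_ihx_i\otimes c_i^2
\]
is full. There is an isomorphism $\ZZ\to\ZZ\otimes\ZZ$ approximately unitarily equivalent to $z\mapsto z\otimes1$ (\cite{JS}). As $A$ is $\ZZ$-stable, there are therefore isomorphisms $\theta\colon A\to A\otimes\ZZ$ with $\theta(h)$ arbitrarily close to $h\otimes1$. The full elements of a unital $\Cstar$-algebra form an open set, so $x\theta(h)x$ is full for a suitable $\theta$. Theorem \ref{general} applies with $x_0=\theta^{-1}(x)$.
\end{proof}

\begin{example}\label{examples}
Bounded 2-quasitraces on unital exact $\Cstar$-algebras are traces (\cite{Haagerup}). So Theorem \ref{one} (i) applies to every simple unital exact $\ZZ$-stable $\Cstar$-algebra. In particular, an element of $\ZZ$ is a commutator if and only if its trace is zero.

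For $2\leq n\leq\infty$, the reduced free group $\Cstar$-algebra $\Cstar_r(\mathbb F_n)$ is simple and exact, and has a unique tracial state. It has strict comparison (\cite{AGKP}), and so it is pure (\cite{APTV}). Its commutators are thus exactly its elements of trace zero. In both cases the commutators form a closed linear subspace.
\end{example}

\begin{remark}
No universal norm bound can be added to Theorem \ref{one} as stated. Popa \cite{Popa} showed that $\|[x,y]-1\|\leq\epsilon$ forces $\|x\|\cdot\|y\|\geq\frac12\log(1/\epsilon)$, and in $\OO_2$ there are nonscalar elements arbitrarily close to $1$. Our proof does not decide whether such a bound holds for simple algebras with a tracial state. We have also not determined whether Theorem \ref{one} (i) extends to nonunital algebras, or whether $\ZZ$-stability can be omitted from (ii). Finally, the hypotheses on 2-quasitraces enter only through Theorem \ref{known} (iii). A 2-quasitrace that is not a trace has recently been announced in \cite{OpenAI}, and we do not know whether these hypotheses can be removed.
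\end{remark}

\end{document}
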